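\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{question}[theo]{Question}
\newcommand{\Mb}{\overline{M}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\df}{\operatorname{def}}
\newcommand{\st}{\mathrm{st}}

\title{Moduli of pointed curves of large genus\\ are not uniruled in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an obstruction to inseparable uniruledness that comes from global one-forms on fibred surfaces. We deduce that for every sufficiently large $g$ there is an $N$ such that $\Mb_{g,n}$ is not uniruled in characteristic $p$ for any $n\ge N$ and any $p\ge N$. To produce the one-forms, we construct effective divisors on $\Mb_g$ that are very singular along the loci of curves with automorphisms.
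\end{abstract}

We prove that for each sufficiently large genus $g$ there is an $N=N(g)$ such that $\Mb_{g,n}$ is not uniruled, and so not unirational, in characteristic $p$ for all $n\ge N$ and $p\ge N$ (Theorem \ref{main2}). More precisely, a non-isotrivial curve over $k(t)$ with generic moduli has fewer than $N$ points, even over the perfect closure. For curves with special moduli there is no such bound \cite{CUV}.

In characteristic zero, non-uniruledness follows from the theorem that $\Mb_g$ is of general type for $g\ge24$ \cite{HM,EH}. That argument says nothing about inseparable families of rational curves, however large $p$ is. For instance, the Fermat surface of degree $m$ is unirational whenever $p\equiv-1 \bmod m$ \cite{SK}.

Sawin \cite{Saw} treated genus one using a variant of Ekedahl's cohomological obstruction. He showed that $\Mb_{1,n}$ is not uniruled for $p>11$ and $n\ge p-2$, and he asked what happens to $\Mb_g$ in large genus. His method needs a Frobenius eigenvalue that is not divisible by $p$, which in genus one comes from an ordinary modular form. As far as we know, no $\Mb_{g,n}$ of large genus had been shown to be non-uniruled in any positive characteristic.

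Our method does not use Frobenius eigenvalues, and it gives a bound on $n$ that is independent of $p$. A rational curve in $\Mb_{g,n}$ gives a fibred surface with $n$ rational sections. If the fibre is generic, we show that this surface has a nonzero one-form, so that the sections are leaves of a foliation. Many such leaves force the canonical class of the foliation to have very small volume. From this we build two rational functions of very small height that generate the function field of the fibre, which is impossible.

Studying rational curves as leaves is Bogomolov's idea \cite{Bog}. Church \cite{Ch} used it in characteristic $p$ for product-quotient surfaces, with a Frobenius descent special to that case. Our treatment of the canonical class follows the theory of McQuillan and Brunella \cite{McQ,Br}. An essential input is the theorem of Bakker and Grushevsky \cite{BG} that the slope of $\Mb_g$ tends to zero, which Farkas \cite{Far} has applied to covering curves in characteristic zero. It does not suffice by itself, because a rational curve in the coarse space need not give a semistable family. We deal with this by counting sections, as Tai \cite{Tai} and Bakker and Grushevsky do, using Mirzakhani's volume estimates \cite{Mir}.

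We do not settle the unpointed case, nor the case where $p$ is small compared to $g$, and we do not compute $N$.

Throughout, $k$ is algebraically closed of characteristic $p$, $B=\mathbb P^1_k$ and $K=k(t)$. Curves over $K$ are smooth, projective and geometrically connected. Such a curve is \emph{generic} if its moduli point is the generic point of $M_{g,\mathbb F_p}$.

\section{An Obstruction from One-Forms}

In this section implied constants depend only on $g$, and $p$ is large in terms of $g$.

\begin{defi}
Let $C/K$ be a non-isotrivial curve of genus $g\ge2$, with minimal regular model $f:S\to B$. Let $F$ be the class of a fibre and $\omega=K_S+2F$. Put
\[\kappa=\omega^2,\qquad \lambda=\deg f_*\omega,\qquad c=12\lambda-\kappa .\]
\end{defi}

We use the following standard facts.
\begin{itemize}
\item The class $\omega$ is nef and $\kappa>0$ \cite{Sz}. Also $K_S^2=\kappa-8(g-1)$, and $c_2(S)=c-4(g-1)$ by Noether's formula.
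\item The number $c$ is the total Artin conductor \cite{Sai}. So there are at most $c$ singular fibres, with at most $2c$ components in all.
\item There are finitely many types of fibres, up to the lengths of chains of $(-2)$-curves \cite{AW}. So each fibre acquires simple normal crossings after $O(1)$ blow-ups. Its multiplicities and self-intersections are then $O(1)$, and $O(1)$ edges leave any connected subgraph of its dual graph. In particular the multiplicities are prime to $p$.
\end{itemize}

\begin{theo}\label{obstruction}
For each $g\ge2$ there is an $N$ with the following property. Let $p\ge N$, and let $C/K$ have genus $g$ and nonzero Kodaira--Spencer class. Suppose that over $\overline K$ its Jacobian is ordinary and simple and its gonality exceeds $g/2$. If $\kappa\ge100c$, then $C$ has fewer than $N$ points over the perfect closure of $K$.
\end{theo}

We first choose $n$ large in terms of $g$, and then $p$ large in terms of $n$. We put $\varepsilon=n^{-1/2}$, assume that there are at least $n+2g-2$ points, and aim for the contradiction $\kappa=O(\varepsilon\kappa)$.

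Here is the plan. Lemma \ref{foliation} produces the foliation. Lemmas \ref{model} and \ref{orbifold} show that, on a suitable model, its tangency with the fibres degenerates at only $O(\varepsilon\kappa)$ points. Near the tangency curve, consider the change in $t$ as one follows a leaf to that curve. Lemma \ref{parts} shows that the negative powers of this quantity have principal parts of height $O(\varepsilon\kappa)$. Suitable combinations of them are principal parts of global functions.

Let $\cF$ be a rank one foliation, not tangent to the general fibre, on a smooth model of $C$. We write $v$ for a local vector field with isolated zeros that generates $\cF$. The \emph{tangency divisor} $D$ is defined over $b\in B$ by $v(t_b)=0$, where $t_b$ is a local parameter at $b$. The canonical class of $\cF$ is $D-2F$. So if $E$ is a smooth invariant curve, the number of zeros of $v|_E$ is
\begin{equation}\label{zeros}
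z(E)=(D-2F)\cdot E+2-2g(E).
\end{equation}
The Milnor number $\mu_q$ is the colength at $q$ of the ideal of coefficients of $v$. It bounds the order at $q$ of $v|_E$.

\begin{lem}\label{foliation}
There is such a foliation on $S$ with $n$ invariant sections $\sigma_1,\dots,\sigma_n$, none contained in $D$. With $d=D\cdot F$ and $\mu=\sum\mu_q$, we have
\[1\le d\le (g-1)/5,\qquad \mu\le c,\qquad |\sigma_i\cdot\sigma_j|=O(\kappa).\]
\end{lem}

\begin{proof}
Serre duality gives $h^2(\Omega^1_S)=h^0(\Omega^1_S)$. Since $\chi(\Omega^1_S)=(K_S^2-5c_2)/6$, we get
\begin{equation}\label{forms}
h^0(\Omega^1_S)\ge(\kappa-5c)/12+g-1>0 .
\end{equation}
Let $\eta$ be a nonzero one-form, and let $\cF$ be its kernel. If $\eta\wedge dt=0$, then $\eta$ is the pullback of a form on $B$. That form is regular because the multiplicities are prime to $p$, which is impossible. So $\eta\wedge df$ is a nonzero section of $\omega$. Its divisor is $M+D$, where $M$ is the divisorial part of the zeros of $\eta$.

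The closure of each of our points is a rational curve, so $\eta$ restricts to zero on it. If the point is not $K$-rational, then $dt$ also restricts to zero, and the curve lies in $M+D$. Discard the at most $2g-2$ curves in $M+D$. This leaves $n$ invariant sections.

If $d=0$, then $v/v(t)$ is a regular lift of $\partial_t$ to $C$, and the Kodaira--Spencer class vanishes. So $d\ge1$. The identity $c_2(S)=M\cdot(D-2F)+\mu$ becomes
\[M\cdot D+2d+\mu=c.\]
One of $M,D$, call it $Z$, has $Z\cdot F=x(2g-2)$ with $x\le1/2$. The Hodge index theorem gives $(Z-x\omega)^2\le0$, so
\[(1-2x)\,\omega\cdot Z+x^2\kappa\le Z\cdot(\omega-Z)= M\cdot D\le c.\]
Hence $x\le1/10$ and $\omega\cdot Z\le5c/4$. Also $M\cdot D\ge0$, so $2d+\mu\le c$.

Suppose that $Z=M$. For any one-form $\eta'$, the two-form $\eta\wedge\eta'$ vanishes on $n>2g-2$ sections, so it is zero. Thus $h^0(\Omega^1_S)=h^0(M)$. The bundle $f_*\cO(M)$ has rank at most $x(2g-2)+1$. As $\omega$ is nef, its summands have degree at most $\omega\cdot M/(2g-2)$. So $h^0(M)\le(g-1)/5+1+c$, contradicting \eqref{forms}. Therefore $Z=D$, which gives the bound on $d$.

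Put $\psi=\omega\cdot\sigma_i=-\sigma_i^2$, $D'=D-x\omega$ and $\sigma'=\sigma_i-\omega/(2g-2)$. By \eqref{zeros}, $D\cdot\sigma_i\le\mu$. Using $D^2=\omega\cdot D-M\cdot D$, we find
\[-D'^2=O(\kappa),\qquad -\sigma'^2\le2\psi,\qquad -D'\cdot\sigma'\ge x\psi-O(\kappa).\]
The intersection form is negative semidefinite on classes of fibre degree zero, and $x\ge1/(2g-2)$. So Cauchy--Schwarz gives $\psi=O(\kappa)$. Finally, $(\sigma_i-\sigma_j)^2\le0$ bounds $\sigma_i\cdot\sigma_j$.
\end{proof}

We keep the same letters for the foliation, its tangency divisor and the sections on other models.

\begin{lem}\label{model}
There is a blow-up $X\to S$ with simple normal crossing fibres such that:
\begin{enumerate}
\item the sum of $|E^2|$ over all components $E$ of singular fibres is $O(n\kappa)$;
\item $\frac1n\sum D\cdot\sigma_i=O(\varepsilon\kappa)$;
\item if a $\mathbb Q$-divisor $Z$ has $0\le Z\cdot F=O(1)$ and $\frac1n\sum Z\cdot\sigma_i\le O(\varepsilon\kappa)$, then $Z^2\le O(\varepsilon\kappa)$.
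\end{enumerate}
\end{lem}

\begin{proof}
First make the fibres simple normal crossing. This does not touch the sections. Then repeatedly blow up singular points of $\cF$ that lie on at least $\sqrt n$ of the sections. A blow-up at a point on $m$ sections lowers $\sum_{i\ne j}\sigma_i\cdot\sigma_j$ by $m(m-1)$, and this sum starts at $O(n^2\kappa)$. So there are $O(n\kappa)$ blow-ups, which gives (1). In the same way, $-\sum\sigma_i^2=O(n^{3/2}\kappa)$ on $X$. Statement (3) now follows by expanding
\[\Big(Z-\frac{Z\cdot F}{n}\sum\sigma_i\Big)^2\le0 .\]

For (2), give each singular point $q$ that lies on some $\sigma_i$ the weight $\mu_q$ if the fibre component through $q$ is invariant, and $\mu_q+1$ otherwise. The total weight starts at no more than $2\mu$. We claim that it never increases.

Blow up $q$, and let $l\ge1$ be the order of vanishing along the exceptional curve $E$ of the pullback of a local form defining $\cF$. The formula for $c_2$ shows that the sum of the Milnor numbers changes by $1-l(l-1)$. There are three cases.
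\begin{itemize}
\item If $E$ is not invariant, then $l\ge2$ and $\cF$ has $l-2$ tangencies with $E$. So $E$ carries at most $l-2$ singular points, and the weight drops.
\item If $E$ and the old component are both invariant, their intersection is a singular point that lies on no section. This saves at least $1$.
\item If only $E$ is invariant, we save the extra $1$ in the weight of $q$.
\end{itemize}
This proves the claim. On $X$ each singular point lies on fewer than $\sqrt n$ sections, so $\sum D\cdot\sigma_i=\sum z(\sigma_i)\le2\mu\sqrt n$.
\end{proof}

A horizontal component of $D$ has degree less than $p$ over $B$, so it is separable and hence not invariant. A vertical curve of multiplicity $e$ in its fibre has multiplicity $e-1$ in $D$ if it is not invariant, and at least $e$ if it is. Let $D^0$ be the non-invariant part of $D$.

We will need models $Y$ whose completed local rings are the invariants of a cyclic group of order $\Lambda_q<p$ acting on $\cO'=k[[y,z]]$, freely away from the origin. Let $\Gamma$ be a component of $D^0$, of multiplicity $m$, passing through $q\in Y$ over $b\in B$. On $\cO'$ choose a generator $v$ of $\cF$ and an equation $u$ of $\Gamma$, both eigenvectors for the group. Write $v(t_b)=u^mw$, and define
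\[\df_q(\Gamma)=\frac1{\Lambda_q}\dim_k\cO'/(u,\,w\,v(u)).\]

\begin{lem}\label{orbifold}
There is a birational morphism $X\to Y$ over $B$, with $Y$ as above, such that each horizontal component $\Gamma$ of $D$ satisfies
\[\sum_q\lceil\df_q(\Gamma)\rceil=O(\varepsilon\kappa).\]
Moreover, a function with poles bounded by $j\Gamma+hF$ on $Y$ has poles bounded by $jD+hF$ on $X$.
\end{lem}

\begin{proof}
Consider the $\mathbb Q$-divisors $P$ on $X$ with $D^0\le P\le D$ and $P\cdot E\ge0$ for every invariant vertical curve $E$. The maximum of two of them is another, so there is a largest one, $P$. Put $V=D-P$. By maximality, $P\cdot E=0$ for each component $E$ of $V$, and $V$ contains no whole fibre. So each connected component $A$ of the support of $V$ is negative definite. Let $\Lambda(A)$ be the absolute value of its determinant. By Lemma \ref{model},
\begin{equation}\label{small}
P^2\le O(\varepsilon\kappa).
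\end{equation}

\emph{The shape of $A$.} For $E\subset A$, the field $v|_E$ vanishes at the nodes of $A$. Let $L$ be a disjoint union of curve germs transverse to $A$, with as many meeting $E$ as $v|_E$ has further zeros. By \eqref{zeros},
\[V\cdot E=D\cdot E=(K_X+A+L)\cdot E .\]
So the coefficients of $V$ along $A$ are the log discrepancies of the pair obtained by contracting $A$, with boundary $L$. They are positive, so this pair is purely log terminal.

We apply the classification of such pairs \cite[\S3.3]{Ko}, which holds in every characteristic. It says that $A$ contracts to a rational singularity, and that $L$ is empty or a single germ. In the second case the minimal resolution is a chain, possibly empty, and $L$ meets one end of it. That end curve has log discrepancy $1/\Lambda(A)$, as does the component of $A$ that meets $L$. If also $p\nmid\Lambda(A)$, the singularity is a cyclic quotient of order $\Lambda(A)$. Note that an invariant vertical curve meeting $A$ from outside can be taken as $L$.

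If $L$ is empty, then $p$ divides $\Lambda(A)$. Indeed, at each node $E\cap E'$ the field $v$ then has nonzero eigenvalues $\alpha$ along $E$ and $\alpha'$ along $E'$. The Camacho--Sad formula, which is the residue theorem for the connection induced on the normal bundle of $E$, gives $\sum\alpha'/\alpha=E^2$ in $k$. Since $A$ is a tree, we can choose $x_E\in k^\times$ with $x_{E'}/x_E=-\alpha'/\alpha$ at every node. This vector is in the kernel of the intersection matrix modulo $p$.

Call $A$ \emph{wild} if $\Lambda(A)\ge p$. We have $\Lambda(A)\le\prod_{E\subset A}|E^2|$, so there are $O(n\kappa/\log p)$ wild components. By our choice of $p$ this is $O(\varepsilon\kappa)$.

Let $Y$ be obtained by contracting each non-wild $A$ to a point, and each wild $A$ to the minimal resolution of its singularity. If we contract every $A$ to a point, then $P$ is the pullback of the image of $D$. This gives the last assertion of the lemma.

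\emph{The main inequality.} On $Y$ we have $D=P+V_Y$. Here $V_Y$ is supported on the wild configurations and has coefficients at most $1$, since these are log discrepancies on minimal resolutions. Each wild configuration meets the horizontal part of $D^0$ at most $d$ times.

The vertical components of $D^0$ are multiple in their fibres, so they come from the first normal crossing model. Hence $O(1)$ of them meet any given $A$, and each has multiplicity and self-intersection $O(1)$. Intersecting such a component with its fibre shows that it meets a wild configuration on $Y$ with multiplicity $O(1)$. Altogether $V_Y\cdot D^0=O(\varepsilon\kappa)$.

Let $\Gamma\subset Y$ be a component of $D^0$ of multiplicity $m$. The zeros of $w$ on $\Gamma$ have total degree $s_1=(D-m\Gamma)\cdot\Gamma$, and those of $v(u)$ have total degree $s_2=(D-2F+\Gamma)\cdot\Gamma$. Thus
\[\sum_q\df_q(\Gamma)=s_1+s_2\le s_1+ms_2\le(m+1)\,D\cdot\Gamma .\]
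An invariant vertical curve $E$ outside $V$ has coefficient at least $1$ in $P$. Expanding $P^2$ and using \eqref{small}, we obtain
\begin{equation}\label{sum}
\sum_{\Gamma\subset D^0}\sum_q\df_q(\Gamma)+\sum_{E}P\cdot E=O(\varepsilon\kappa),
\end{equation}
where the last sum is over these curves $E$. All the terms are nonnegative.

\emph{Points of large order.} A nonzero $\df_q(\Gamma)$ is at least $1/\Lambda_q$. So it remains to find $\Lambda_0=O(1)$ such that only $O(\varepsilon\kappa)$ points have $\Lambda_q>\Lambda_0$.

Suppose first that $q$ lies on an invariant vertical curve $E$ of $Y$. By \eqref{zeros},
\[P\cdot E=-2+\sum_{A\cap E\neq\emptyset}\Big(1-\frac1{\Lambda(A)}\Big)+(\text{a nonnegative integer}).\]
A nonnegative number of this form is at least $1/42$ if some $\Lambda(A)\ge7$. It follows that $P\cdot E\ge j/126$ if $j$ of the $\Lambda(A)$ are at least $7$. So \eqref{sum} bounds the number of such $q$ with $\Lambda_q\ge7$.

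Suppose now that $D=D^0$ near $q$, and write $\Lambda=\Lambda_q>1$. Let $\nu$ be the valuation of the end curve that meets $L$. In suitable coordinates it is monomial, with $\nu(y)=1/\Lambda$ and $\nu(z)\le1$. This curve is invariant and has coefficient $1/\Lambda$ in $V$, so
\[\nu(v(a))\ge\nu(a)-1/\Lambda\]
for every eigenfunction $a\in\cO'$. Hence $\nu(v(t_b))\ge1/2$.

Up to a unit, $v(t_b)$ is a product of $O(1)$ equations of components of $D^0$. So one of them, the equation $u$ of some $\Gamma$, has $\nu(u)\ge\theta$, where $1/\theta=O(1)$. If $\Lambda\ge2/\theta$, then
\[\df_q(\Gamma)\ge\frac1\Lambda\cdot\frac{\nu(u)\,\nu(v(u))}{\nu(y)\,\nu(z)}\ge\frac{\theta^2}2 .\]
So \eqref{sum} bounds the number of these points too.
\end{proof}

Fix a horizontal component $\Gamma$ of $D$, of multiplicity $m$. Put $e=m+1$, $J=2g+2$ and $R=(J+1)e$. Then $R<p$, and
\begin{equation}\label{deg}
e\,(\Gamma\cdot F)\le2d<g/2.
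\end{equation}
At the generic point of $\Gamma$, put $\partial=v/v(u)$ and
\[r(a)=\sum_{i<R}\frac{(-u)^i}{i!}\,\partial^ia \pmod {u^R}.\]
This is the unique element with $r(a)\equiv a \bmod u$ and $v(r(a))\equiv0\bmod u^{R-1}$. So $r$ is a ring homomorphism that does not depend on $u$ or $v$. Since $\partial t$ has order $m$, the element $t-r(t)$ has order exactly $e$. Put
\[\varphi=\frac1{t-r(t)} .\]
For $j\le J$, the principal part of $\varphi^j$ along $\Gamma$ is well defined.

\begin{lem}\label{parts}
There is an integer $0\le h=O(\varepsilon\kappa)$ such that, for each $j\le J$, the principal part of $\varphi^j$ defines a map
\[\cO_B(-h)\longrightarrow f_*\big(\cO_Y(Je\Gamma)/\cO_Y\big).\]
\end{lem}

\begin{proof}
Let $\varphi_b=1/(t_b-r(t_b))$. For $t_b=t-b$ this is $\varphi$, and for $t_\infty=1/t$ we have $\varphi=t_\infty-t_\infty^2\varphi_\infty$. By Lemma \ref{orbifold}, it suffices to show the following at each $q\in\Gamma$ over $b$. Multiplying $\varphi_b^j$ by $t_b^{O(\lceil\df_q(\Gamma)\rceil)}$ makes it the principal part of an element of $u^{-je}\cO'$. We can then average over the group.

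Put $\rho=w\,v(u)$. The formula for $r$ has only powers of $v(u)$ in its denominators, and the leading coefficient of $t_b-r(t_b)$ is $w/(e\,v(u))$. So $\varphi_b^j$ has the same principal part as an element of $\rho^{-i}u^{-je}\cO'$, with $i=O(1)$.

Write $\Delta=\lceil\df_q(\Gamma)\rceil$. Consider a branch of $u=0$ with stabilizer of order $\Lambda'$. On this branch, $t_b$ has order at least $\Lambda'$. Summing over the conjugate branches shows that $\rho$ has order at most $\Lambda'\Delta$ there. Hence $t_b^{2\Delta}/(\rho\,v(u))$ is integral over $\cO'/u$.

The partial derivatives of $u$ lie in the conductor of $\cO'/u$, so $v(u)$ does too. Therefore $t_b^{2\Delta}\in(\rho,u)$. It follows that $t_b^{2\Delta(i+je)}\in(\rho^i,u^{je})$, which is what we need.
\end{proof}

\begin{proof}[Proof of Theorem \ref{obstruction}]
The singularities of $Y$ are rational, so $\mathcal E=R^1f_*\cO_Y$ equals $R^1f_*\cO_S$, a vector bundle of rank $g$. By ordinarity, the Frobenius pullback of $\mathcal E$ injects into $\mathcal E$. So $\mathcal E$ has no summand of positive degree.

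For $j\le J$, Lemma \ref{parts} and the connecting homomorphism give a map $\cO(-h)^{j}\to\mathcal E$, defined by $\varphi,\dots,\varphi^j$. Let $\mathcal K_j$ be its kernel. Then $\deg\mathcal K_j\ge-jh$, and $\mathcal K_j$ has no summand of positive degree. So $\mathcal K_j(Jh)$ is globally generated. Since $H^1(B,\cO(Jh))=0$, its sections lift to $H^0(Y,Je\Gamma+JhF)$.

The rank of $\mathcal K_j$ exceeds that of $\mathcal K_{j-1}$ for at least $J-g>J/2$ values of $j$, and hence for two consecutive values. We obtain functions
\[x_1,x_2\in H^0(Y,Je\Gamma+JhF)\]
with poles of exact orders $je$ and $(j+1)e$ along $\Gamma$.

Let $C'$ be the curve with function field $K(x_1,x_2)$. The only pole of $x_1$ on $C$ is $\Gamma$. So $C\to C'$ has a fibre supported on $\Gamma$, with ramification index dividing $e$. By \eqref{deg} its degree is less than $g/2$, and in particular it is separable. The gonality hypothesis shows that $C'$ has positive genus. The Jacobian of $C$ is simple, so $C'$ has genus $g$, and $C'=C$.

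Thus $(f,x_1,x_2)$ maps $X$ birationally onto a hypersurface $\Sigma\subset B\times\mathbb P^1\times\mathbb P^1$. Let $Q_1,Q_2$ be the polar divisors of $x_1,x_2$ on $X$. They are nef, and by Lemma \ref{orbifold} they are bounded by $JeD+JhF$. So Lemma \ref{model} gives $(Q_1+Q_2)^2=O(\varepsilon\kappa)$.

The degree $h'$ of the equation of $\Sigma$ in the variable $t$ is at most $Q_1\cdot Q_2$, so $h'=O(\varepsilon\kappa)$. By adjunction, the direct image of $\omega_{\Sigma/B}$ is a sum of copies of $\cO(h')$. It contains $f_*\omega$. Hence
\[\kappa\le12\lambda\le12gh'=O(\varepsilon\kappa),\]
which is false for large $n$.
\end{proof}

\section{Application to the Moduli Space of Pointed Curves}

We must now verify that $\kappa\ge100c$ for generic curves. For semistable families this follows from the slope of $\Mb_g$. A fibre that is not semistable contributes to $c$ according to the size of the subcurve moved by inertia. To account for this, we need a divisor that is very singular along curves with automorphisms. From now on implied constants are absolute, and $\kappa_1$ is the usual ample class on the stack of stable pointed curves.

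Let $\gamma$ be an automorphism of a stable curve $C_0$, of order prime to the characteristic. For each $\gamma$-orbit $i$ of irreducible components, let $C_i$ be the normalization of their union. Let $e_i$ be the order of $\gamma$ on $C_i$, let $\chi_i$ be the degree of $\omega_{C_0}$ on $C_i$, and let $h_i$ be the genus of $C_i/\gamma$. On this quotient we mark the $b_i'$ images of branches of nodes and the $b_i''$ other branch points. Put $b_i=b_i'+b_i''$.

The number $\chi_i/e_i$ is minus the Euler characteristic of a hyperbolic orbifold, so it is at least $1/42$ and at least $2h_i-2+b_i/2$. Therefore
\begin{equation}\label{orb}
2h_i-2+b_i'\le\chi_i/e_i,\qquad e_i\le42\chi_i,\qquad e_i(2h_i+b_i)\le170\chi_i .
\end{equation}
Call the orbit \emph{moved} if $e_i>1$, and \emph{fixed} otherwise. Let $\chi$ be the sum of the $\chi_i$ over the moved orbits.

The pairs $(C_0,\gamma)$ form the inertia stack, which is smooth. The number $\chi$ is constant on each of its components $\cZ$, because a node joining a moved component to a fixed one cannot be smoothed equivariantly. Let $\beta=\sum b_i'$ for the general member of $\cZ$.

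Choose coordinates on the deformation space of $C_0$ that are eigenfunctions for $\gamma$. Give weight $w\in[0,1)$ to a coordinate with eigenvalue $\exp(2\pi\sqrt{-1}\,w)$. The \emph{weight} of a power series is the least weight of its monomials. It is independent of the coordinates, since an eigenfunction with that eigenvalue has weight at least $w$.

\begin{defi}\label{deep}
Fix constants $\chi_0\ge1$ and $0<\beta_0\le1$. A component $\cZ$ is \emph{sparse} if $\chi\ge\chi_0$ and $\beta\le\beta_0\chi$. A nonzero section $\Phi$ of a positive multiple $a\kappa_1$ on $\Mb_{g,\overline{\mathbb Q}}$ is \emph{deep} if it has weight at least $2400a\chi$ along every sparse $\cZ$.
\end{defi}

\begin{prop}\label{slope}
Let $g$ be large in terms of $\chi_0$ and $\beta_0$, and suppose that a deep section exists. Then for $p$ large in terms of $g$, every generic non-isotrivial curve of genus $g$ over $K$ has $\kappa\ge100c$.
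\end{prop}

\begin{proof}
Let $\kappa_\st,\lambda_\st,\delta_\st$ be the degrees of $\kappa_1$, the Hodge class and the boundary on a stable model, divided by the degree of the base change. The pullback of $\omega$ exceeds the stable dualizing class by an effective vertical divisor, and both are nef. So $\kappa\ge\kappa_\st$.

As $p>2g+1$, stable reduction at $b\in B$ occurs over a tame extension $\pi^e=t_b$. Let $(C_0,\gamma)$ be the stable fibre, where $\gamma$ is the generator of inertia that multiplies $\pi$ by the reduction of $\exp(2\pi\sqrt{-1}/e)$. Let $\chi_b$ be its invariant $\chi$. Let $\delta_b$ be its contribution to $\delta_\st$, which is the sum of the thicknesses of its nodes when $t_b$ has valuation $1$.

Regular two-forms on $S$ are the invariant two-forms on the stable model. So near $b$, the bundle $f_*\omega$ has a basis of elements $\pi^{-j}\theta$. Here $\theta$ runs through an eigenbasis of the stable Hodge bundle, $0\le j<e$, and $j=0$ when $\theta$ is invariant. Thus the contribution of $b$ to $\lambda-\lambda_\st$ is at most the rank of $\gamma-1$ on $H^0(\omega_{C_0})$. The image of $\gamma-1$ consists of differentials supported on the moved subcurve, so this rank is at most $\chi_b$. Hence
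\begin{equation}\label{cond}
c=12\lambda-\kappa\le\delta_\st+12\sum_b\chi_b .
\end{equation}

For large $p$, the reduction of $\Phi$ is nonzero and keeps its weights. It does not vanish at the moduli point of $C$, which is generic. By equivariance, a coordinate of weight $w$ has valuation at least $w$ along the stable model. So the sum of $\chi_b$ over the sparse fibres is at most $\kappa_\st/2400$.

For the other fibres we claim that $\chi_b\le c_1\delta_b$, where $c_1$ depends only on $\chi_0$ and $\beta_0$. A node joining orbits $i$ and $i'$ has thickness at least $1/(e_ie_{i'})$, because $\gamma^{e_ie_{i'}}$ acts trivially on both branches.

If $0<\chi_b<\chi_0$, some node joins a moved orbit to a fixed one, and \eqref{orb} gives the claim. Otherwise we may assume that $C_0$ has more than $\beta_0\chi_b$ orbits of branches of nodes. By \eqref{orb}, at most $340\chi_b/\Lambda$ of these belong to nodes that touch an orbit with $e_i>\Lambda$. Taking $\Lambda=680/\beta_0$ leaves at least $\beta_0\chi_b/4$ nodes of thickness at least $\Lambda^{-2}$. This proves the claim.

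Now \eqref{cond} gives
\[c\le(1+12c_1)\,\delta_\st+\kappa_\st/200 .\]
Bakker and Grushevsky \cite[Theorem 1.1]{BG} prove that over $\mathbb C$ the class $s\lambda-\delta$ on $\Mb_g$ is $\mathbb Q$-effective for some $s=O((\log g)^{-2})$. So for large $g$, a multiple of $\kappa_1-200(1+12c_1)\delta$ has a nonzero section. We may take it to be defined over $\mathbb Q$ and reduce it modulo $p$. Evaluating it on $C$ gives $(1+12c_1)\delta_\st\le\kappa_\st/200$.
\end{proof}

\begin{theo}\label{main1}
Let $g$ be as in Proposition \ref{slope}, and suppose that a deep section exists. Then there is an $N$ such that for $p\ge N$:
\begin{enumerate}
\item every generic non-isotrivial curve of genus $g$ over $K$ has fewer than $N$ points over the perfect closure of $K$;
\item $\Mb_{g,n,\overline{\mathbb F}_p}$ is not uniruled for any $n\ge N$.
\end{enumerate}
\end{theo}

\begin{proof}
A generic curve has no automorphisms. Its Jacobian is ordinary \cite{Kob}, and it is simple because the monodromy is the full symplectic group \cite{DM}. Its gonality is $\lfloor(g+3)/2\rfloor$, which for large $p$ follows from the case of characteristic zero.

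The moduli map of $C$ is a power of Frobenius followed by a map with nonzero differential. Removing the Frobenius changes neither the genericity of $C$ nor its points over the perfect closure. So we may assume that the Kodaira--Spencer class is nonzero. Then (1) follows from Proposition \ref{slope} and Theorem \ref{obstruction}.

Suppose that $\Mb_{g,n}$ is uniruled. Let $k$ be the algebraic closure of the function field of the parameter space of a uniruling. We get a nonconstant $k(t)$-point of $M_{g,n}$ lying over the generic point. As there are no automorphisms, it comes from a generic curve $C/K$ with $n$ distinct rational points. If $C$ were isotrivial it would be constant, and so would its points, since $g\ge2$. So $C$ is non-isotrivial, and (1) gives $n<N$.
\end{proof}

\section{Calculations with Weil--Petersson Volumes}

It remains to find a deep section. We work over $\mathbb C$, which suffices because the conditions are linear and defined over $\overline{\mathbb Q}$.

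Let $V_{h,b}$ be the Weil--Petersson volume of $M_{h,b}$, and put $m=3h-3+b$. The classes $\psi_j$ are nef. Mirzakhani \cite[\S\S1, 3]{Mir} proves that, for $x_j\ge0$,
\begin{equation}\label{wp}
\frac{(\kappa_1+\sum x_j\psi_j)^m}{m!}\le(2\pi^2)^{-m}\exp\Big(\pi\sum\sqrt{x_j}\Big)V_{h,b},
\end{equation}
with equality when all $x_j=0$. She also proves that $V_{h-1,b+4}\le V_{h,b+2}$, and that for fixed $b$ the volume $V_{h,b}$ is within a factor $h^{O(1)}$ of $(4\pi^2)^{2h-2+b}(2h-2+b)!$. It follows that, whenever $2h+b=O(g)$,
\begin{equation}\label{vol}
V_{h,b}\le g^{O(1)}(4\pi^2)^{2h-2+b}(2h-2+b)! .
\end{equation}
It also follows that, for large and divisible $a$,
\begin{equation}\label{total}
h^0(\Mb_g,a\kappa_1)\ge a^{3g-3}\,g^{-O(1)}\,(2\pi^2)^{3-3g}(4\pi^2)^{2g-2}(2g-2)! .
\end{equation}

\begin{prop}\label{exists}
There are absolute constants $\chi_0$ and $\beta_0$ for which a deep section exists in every sufficiently large genus.
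\end{prop}

The idea is that the quotient by $\gamma$ at least halves the Euler characteristic of the moved subcurve. Volumes grow factorially, so this gains a factor of about $g^{-\chi/2}$. Imposing the required weight costs only $\exp(O(\chi\sqrt{\log g}))$. Sparseness makes the choices of dual graph negligible.

\begin{proof}
We show that, for large and divisible $a$, the number of linear conditions in Definition \ref{deep} is less than \eqref{total}.

Fix a sparse $\cZ$ with general member $(C_0,\gamma)$. There are at most $\beta+1$ orbits of components. Let $N_w$, for $0<w<1$, be the eigenbundles of the conormal bundle of $\cZ$. Refining the weight filtration by powers of the ideal of $\cZ$, we see that $\cZ$ imposes at most
\begin{equation}\label{conds}
\sum_{\sum n_ww<2400a\chi}h^0\Big(\cZ,\ \cO(a\kappa_1)\otimes\bigotimes_w\operatorname{Sym}^{n_w}N_w\Big)
\end{equation}
conditions.

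\emph{The conormal directions.} They are of two kinds.

(i) Each moved orbit contributes the nontrivial eigenspaces in the quadratic differentials on $C_i$ with simple poles at the nodes. The weights are $j/e_i$ with $0<j<e_i$. Each eigenspace is the space of sections of a line bundle of degree at most $4h_i-4+2b_i$ on the quotient, so it has dimension at most $4h_i+2b_i$. By \eqref{orb}, the total rank $r_i$ is $O(\chi_i)$. Taken over all directions of this kind,
\[\sum1/w=O(\chi\log g),\qquad\prod1/w=\exp(O(\chi)).\]
For a fixed orbit put $r_i=0$.

(ii) Each orbit of $s$ nodes contributes its smoothing parameters, with weights $(w_0+j)/s$ for $0\le j<s$. Here $w_0>0$, since the general member of $\cZ$ has no equivariantly smoothable node. In particular every node touches a moved orbit, so there are $O(\chi)$ nodes. Suppose that the two branches lie on $C_i$ and $C_{i'}$, with ramification indices $\rho$ and $\rho'$ over the quotients. Then $w_0\ge1/(2\rho\rho')$ and $s\rho'\le e_{i'}$. Taken over all directions of this kind,
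\[\prod1/w\le g^{O(\beta)}\exp(O(\chi)).\]

Let $\nu$ be the codimension of $\cZ$. The number of monomials of weight less than $2400a\chi$ in the conormal directions is asymptotic to
\begin{equation}\label{monos}
\frac{(2400a\chi)^\nu}{\nu!\,\prod w}\le a^\nu g^{O(\beta)}\exp(O(\chi)).
\end{equation}

\emph{Passing to line bundles.} Let $H$ parametrize general members of $\cZ$ together with an ordering of the orbits and of the marked points on each quotient. It is generically finite over the coarse space $Z$ of $\cZ$ and over $\Pi=\prod M_{h_i,b_i}$. Put
\[\tau(\cZ)=\deg(H/\Pi)/\deg(H/Z).\]
Now add $r_i$ further marked points to the $i$th quotient. Choose a normal projective $W$, generically finite of constant degree over the resulting parameter space, that maps to $\cZ$ and to the product of the stacks $\Mb_{h_i,b_i+r_i}$. We also require that $W$ carry the admissible covers of the quotients, with lifts of all marked points.

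Evaluate each eigenspace in (i) at as many of the new points as its rank. This embeds it into a sum of line bundles of classes $2\psi_j$. Each eigenline in (ii) embeds into a line bundle of class $\psi/\rho+\psi'/\rho'$, where $\psi$ and $\psi'$ are taken on the quotients. So on $W$ the bundle in \eqref{conds} has a filtration whose quotients embed into sums of line bundles. There is one line bundle for each monomial, of class $a(\kappa_1+\sum x_j\psi_j)$, where $\kappa_1$ is pulled back from $\Mb_g$.

We claim that
\begin{equation}\label{roots}
\sum\sqrt{x_j}=O(\chi\sqrt{\log g}).
\end{equation}
For the new points we have $\sum w_jx_j=O(\chi)$ and $\sum1/w_j=O(\chi\log g)$, so this follows from Cauchy--Schwarz. For the nodes, suppose that the part of the monomial belonging to one orbit of nodes has weight $ay$. It has degree at most $ays/w_0\le2ay\rho e_{i'}$, so it contributes $x_j=O(ye_{i'})$ at the marked point on $C_i/\gamma$. The sum of the $y$ is $O(\chi)$. By \eqref{orb} and sparseness, so is the sum of $e_{i'}$ over all orbits of branches. Cauchy--Schwarz applies again.

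\emph{Counting sections.} Write $\kappa^{(i)}$ for the class $\kappa_1$ of the $i$th factor. Forgetting a marked point lowers $\kappa_1$ by a nef class. So the pullback of $\kappa_1$ from $\Mb_g$ is $\sum e_i\kappa^{(i)}$ minus a nef class.

Let $A$ be $\sum_{\text{moved}}e_i\kappa^{(i)}$ plus a small ample class on $W$, which we will let tend to zero. Put $r=\sum r_i$, and let $G$ be the generic fibre of $W\to Z$. Since $A$ is ample, $aA$ has asymptotically $a^r(A^r\cdot G)/r!$ sections that are linearly independent over $\mathbb C(Z)$. Multiplication by them embeds that many copies of the space in \eqref{conds} into the sections on $W$ of the same bundle twisted by $aA$.

All the line bundles that occur are nef. So their sections are bounded by asymptotic Riemann--Roch, uniformly in the monomial by Fujita's vanishing theorem. The degree of $W$ over the parameter space cancels. Hence each monomial contributes at most
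\[a^{\dim\cZ}\,\tau(\cZ)\exp(O(\beta+1))\prod_i I_i .\]
Here, with $m_i=3h_i-3+b_i+r_i$, we have $I_i=(\kappa^{(i)}+\sum x_j\psi_j)^{m_i}/m_i!$ for a fixed orbit, and
\[I_i=\frac{(2e_i\kappa^{(i)}+\sum x_j\psi_j)^{m_i}/m_i!}{\big((e_i\kappa^{(i)})^{r_i}\cdot G_i\big)/r_i!}\]
for a moved orbit, where $G_i$ is a fibre of $\Mb_{h_i,b_i+r_i}\to\Mb_{h_i,b_i}$.

On $G_i$ the class $\kappa^{(i)}$ is the sum of the nef $\psi$-classes of the successive new points. So the denominator is at least
\[e_i^{r_i}\,(2h_i-2+b_i)(2h_i-1+b_i)\cdots(2h_i-3+b_i+r_i).\]
By \eqref{orb}, \eqref{wp} and \eqref{vol}, a moved orbit therefore has
\[I_i\le g^{O(1)}\exp\Big(O(\chi_i)+\pi\sum\sqrt{x_j}\Big)(2h_i+b_i)! .\]
For the fixed orbits, $\sum\chi_i=2g-2-\chi$ and $\sum m_i\ge3g-3-O(\chi)$. So by \eqref{wp} and \eqref{vol}, the product of their $I_i$ is at most
\[g^{O(\beta+1)}\exp\Big(O(\chi)+\pi\sum\sqrt{x_j}\Big)(2\pi^2)^{3-3g}(4\pi^2)^{2g-2}(2g-2-\chi)! .\]

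\emph{Summing over $\cZ$.} Given $\beta$, there are $g^{O(\beta+1)}$ choices of the numerical data $(e_i,h_i,b_i',b_i'')_i$. Fix these data and the pointed quotients. There are then at most $\prod e_i^{2h_i+b_i}=\exp(O(\chi))$ choices of cyclic covers, and $g^{O(\beta)}$ ways of gluing them. This bounds the sum of $\deg(H/\Pi)$ over all $\cZ$ with these data.

On the other hand, we may reorder the $b_i''$ branch points, and a general curve with unordered marked points has $O(1)$ automorphisms. So $\deg(H/Z)\ge\exp(-O(\beta+1))\prod b_i''!$.

By \eqref{orb}, the sum of $2h_i+b_i'$ over the moved orbits is at most $\chi/2+2\beta+2$. Hence
\[\prod_{\text{moved}}\frac{(2h_i+b_i)!}{b_i''!}\le\exp(O(\chi))\prod_{\text{moved}}(2h_i+b_i')!\le\exp(O(\chi))\,g^{\chi/2+O(\beta+1)} .\]
Also $(2g-2-\chi)!\le\exp(O(\chi))\,g^{-\chi}(2g-2)!$.

Combine these estimates with \eqref{monos} and \eqref{roots}. The total number of conditions, divided by \eqref{total}, is at most
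\[\sum_{\chi\ge\chi_0}\ \sum_{\beta\le\beta_0\chi}g^{c_2(\beta+1)}\exp\big(O(\chi\sqrt{\log g})\big)\,g^{-\chi/2},\]
for an absolute constant $c_2\ge1$ that does not depend on $\chi_0$ or $\beta_0$. Take $\chi_0=8c_2$ and $\beta_0=1/(8c_2)$. For large $g$ the sum is then at most $\sum_{\chi\ge\chi_0}(\chi+1)g^{-\chi/8}<1$.
\end{proof}

\begin{theo}\label{main2}
There is a $g_0$ such that for every $g\ge g_0$ there is an $N$ with the following property. For every prime $p\ge N$ and every $n\ge N$, the space $\Mb_{g,n,\overline{\mathbb F}_p}$ is not uniruled. Moreover, in these characteristics every generic non-isotrivial curve of genus $g$ over $k(t)$ has fewer than $N$ points over the perfect closure of $k(t)$.
\end{theo}

\begin{proof}
Combine Proposition \ref{exists} with Theorem \ref{main1}.
\end{proof}

Two cases of the problem remain open.

\begin{question}
Is $\Mb_g$ itself non-uniruled when $g$ is large and $p$ is large in terms of $g$?
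\end{question}

Proposition \ref{slope} does not involve marked points. So a rational curve through the generic point of $\Mb_g$ would give a surface with $\kappa\ge100c$, and hence with many one-forms. The marked points are what make the foliation have small volume in \eqref{small}, and we do not have a substitute for them.

\begin{question}
For a fixed prime $p$, is $\Mb_{g,n}$ non-uniruled when $g$ is large and $n$ is large in terms of $g$?
\end{question}

To use our method here, one would need a version of Proposition \ref{exists} for wild automorphisms. One would also need a version of Lemma \ref{parts} that allows inseparable tangency curves and wild quotient singularities.

\end{document}
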